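\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\veps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bv}{\mathbf v}
\newcommand{\Eb}{E_{\rm b}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{\Large\textbf{Long-time dynamics of the nonlinear Choquard equation: asymptotic velocities, clusters, and radiation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:}
We study solutions of $i\partial_t\psi+\Delta\psi+(I_\alpha*|\psi|^p)|\psi|^{p-2}\psi=0$ that remain bounded in $H^1(\RN)$, with no assumption of smallness or symmetry. The focusing nonlinear Schr\"odinger equation is included as $\alpha=0$.
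We prove that the distribution of $x/t$ always converges, and that the part of the solution which does not disperse forms countably many clusters moving along straight rays.
In the mass-subcritical range, which contains the Schr\"odinger--Newton equation, this describes every finite-energy solution. If the variance is finite, we also obtain an exact energy balance and a dichotomy between permanent binding and dispersion at a polynomial rate.
In the mass-critical and supercritical ranges, with $\alpha=0$ or $\alpha\le N-1$, the solution is asymptotically the sum of finitely many clusters and a free wave.
The proofs rest on a convexity principle, obtained from walls whose positions are chosen by the solution.
The internal structure of the clusters remains open.}

\tableofcontents

\section{Introduction and main results}

This paper concerns the long-time behavior of the Choquard flow
\begin{equation}\label{eq:flow}
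i\partial_t\psi+\Delta\psi+\cN(\psi)=0,\qquad
\cN(u)=(I_\alpha*|u|^p)|u|^{p-2}u,\qquad x\in\RN,
\end{equation}
where $N\ge1$ and $I_\alpha(x)=c_{N,\alpha}|x|^{\alpha-N}$ is the Riesz potential. We put $I_0*f=f$, so that $\alpha=0$ gives the nonlinear Schr\"odinger equation (NLS) with nonlinearity $|u|^{2p-2}u$. Throughout,
\begin{equation}\label{eq:range}
\begin{cases}
1<p<\frac{N}{(N-2)_+},&\alpha=0,\\[1mm]
2\le p<\frac{N+\alpha}{(N-2)_+},&0<\alpha<N.
\end{cases}
\end{equation}
We use the exponents
\[
\beta=N(p-1)-\alpha\in(0,2p),\qquad q=\frac{2Np}{N+\alpha},\qquad a=\frac{4p}{\beta}>2 .
\]
The Cauchy problem is locally well posed in $H^1$, with solutions in $C_tH^1\cap L^a_{\rm loc}W^{1,q}$; see \cite{Caz,AR}. The flow conserves the mass $M=\|\psi\|_2^2$ and the energy
\[
E(\psi)=\frac12\|\nabla\psi\|_2^2-\frac1{2p}D(\psi),\qquad D(u)=\int_{\RN}(I_\alpha*|u|^p)|u|^p\dd x .
\]
We call $\psi$ a \emph{bounded solution} if it is defined for all $t\ge0$ and
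\[
\Lambda:=\sup_{t\ge0}\|\psi(t)\|_{H^1}<\infty .
\]
In the mass-subcritical range $\beta<2$, every solution is bounded. This range contains the Schr\"odinger--Newton, or Choquard--Pekar, equation $N=3$, $\alpha=p=2$, which models polarons and self-gravitating bosons.

The positive standing waves of \eqref{eq:flow} are now well understood. After the work of Lieb \cite{Lieb} and of Moroz and Van Schaftingen \cite{MVS}, Xia, Zhang and Zhang \cite[Theorem~1.2]{XZZ} proved that, for $N\ge3$, $\alpha\ge2$ and $p$ as in \eqref{eq:range}, the equation $-\Delta Q+Q=\cN(Q)$ has exactly one positive $H^1$-solution up to translations, and that it is nondegenerate. See also Fan, Li and Zhang \cite{FLZ}, and Kwong \cite{Kwong} for $\alpha=0$. The main reason for wanting such a classification is dynamical. One expects a general solution to separate into localized objects moving at constant velocities, plus radiation.

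The known results in this direction mostly concern special regimes. Ground states are orbitally stable when $\beta<2$ \cite{CL}. Solutions below the ground state scatter when $\beta>2$ \cite{AR}; see \cite{MMRZ} for the mass-critical Hartree equation. Krieger, Martel and Rapha\"el \cite{KMR} constructed two-soliton solutions of the Schr\"odinger--Newton equation. For large data, Tao decomposed bounded solutions of NLS into radiation and a localized remainder in the radial three-dimensional cubic case \cite{Tao04}. He obtained a compactness theorem without symmetry in the mass-supercritical case when $N\ge5$ \cite{Tao07}. Liu and Soffer \cite{LS} treated radial solutions of general equations. Soffer and Wu \cite{SW} identified the free component of nonradial solutions, and localized the remainder when the interaction is confined to a prescribed region. To our knowledge, it was not known that the localized parts of a nonradial solution have asymptotic velocities, even for a general $H^1$-perturbation of one stable soliton.

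For finitely many particles, the corresponding theory is due to Marchal and Saari \cite{MS} in Newtonian mechanics, and to Sigal and Soffer \cite{SS}, Graf \cite{Graf} and Derezi\'nski \cite{Der} in quantum mechanics. The quantum proofs use Graf's convex function of $x/t$, which is flat in the directions where the particles interact. Two difficulties arise for \eqref{eq:flow}. First, the interaction takes place wherever the solution concentrates, so its location is unknown. Second, when $\beta<2$ there are solitons of arbitrarily small mass, so the number of interacting objects need not be finite.

Our first result gives asymptotic velocities in the whole range \eqref{eq:range}. Define a measure $\mu_t$ on velocity space by
\[
\int\varphi\dd\mu_t=\int_{\RN}\varphi(x/t)|\psi(t,x)|^2\dd x .
\]
Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\le\zeta\le1$, $\zeta=1$ on $B(0,1)$, and $\sqrt{1-\zeta^2}$ smooth.

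\begin{Theorem}\label{thm:velocity}
Let $\psi$ be a bounded solution. As $t\to\infty$, $\mu_t$ converges weakly to a measure $\mu$ of total mass $M$.

Let $v_1,v_2,\dots$ be the atoms of $\mu$ and $m_1\ge m_2\ge\cdots$ their masses. There is a function $R(t)\to\infty$, with $R(t)=o(t)$, such that the clusters
\begin{equation}\label{eq:clusters}
\psi_j(t,x)=\zeta\Bigl(\frac{x-v_jt}{R(t)}\Bigr)\psi(t,x)
\end{equation}
satisfy $\|\psi_j(t)\|_2^2\to m_j$ and, for every $n\ge0$,
\begin{equation}\label{eq:dispersion}
\limsup_{t\to\infty}\Bigl\|\psi(t)-\sum_{j\le n}\psi_j(t)\Bigr\|_q\le Cm_{n+1}^c .
\end{equation}
Here $C,c>0$ depend only on $N,\alpha,p,\Lambda$, and we put $m_j=0$, $\psi_j=0$ if $\mu$ has fewer than $j$ atoms.
\end{Theorem}

The radius $R(t)$ cannot be taken bounded. In the parabolic solutions of \cite{KMR}, two solitons have the same asymptotic velocity and separate like $t^{2/3}$.

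We now turn to the energy of the clusters. For $\beta<2$, let
\[
\cE(m)=\inf\{E(u):\|u\|_2^2=m\}=\cE(1)\,m^{\frac{2p-\beta}{2-\beta}}<0,
\]
and let $\cO_m$ be the set of minimizers. By concentration-compactness \cite{Lions,CL,MVS}, every sequence with $\|u_n\|_2^2\to m$ and $E(u_n)\to\cE(m)$ is precompact in $H^1$ modulo translations. Every minimizer is, up to phase and scaling, a positive solution of $-\Delta Q+Q=\cN(Q)$. The uniqueness theorems quoted above therefore give
\begin{equation}\label{eq:orbit}
\cO_m=\{e^{i\theta}Q_m(\cdot-y):\theta\in\R,\ y\in\RN\}
\quad\text{if $\alpha=0$, or if $N\ge3$ and $\alpha\ge2$.}
\end{equation}

\begin{Theorem}\label{thm:energy}
Let $\beta<2$, and let $\psi$ be a solution with $|x|\psi(0)\in L^2$. Then $\mu$ has finite second moment, and the binding energy
\[
\Eb:=E(\psi)-\frac18\int|v|^2\dd\mu(v)
\]
has the following properties.
\begin{enumerate}
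\item[(1)] $\displaystyle\sum_j\cE(m_j)\le\Eb=-\frac{2-\beta}{4p}\lim_{T\to\infty}\frac1T\int_0^TD(\psi(t))\dd t\le0$.
\item[(2)] If $\Eb<0$, then $\mu$ has an atom and $\liminf_{t\to\infty}D(\psi(t))\ge2p|\Eb|$. If $\Eb=0$, then
\[
\frac1T\int_0^TD(\psi(t))\dd t=O(T^{-c})\qquad\text{for some }c=c(N,\alpha,p)>0 .
\]
\item[(3)] If $\Eb=\sum_j\cE(m_j)$, then for every atom $v_j$ the $H^1$-distance from $e^{-iv_j\cdot x/2}\psi_j(t)$ to $\cO_{m_j}$ tends to zero. Under \eqref{eq:orbit}, each cluster is then a single moving ground state.
\end{enumerate}
\end{Theorem}

\begin{corollary}\label{cor:soliton}
Let $\beta<2$, assume the condition in \eqref{eq:orbit}, and fix $m>0$ and $\veps>0$. If $\psi(0)$ is sufficiently close to $Q_m$ in $H^1$, there are $\theta(t)$ and $x(t)$ such that
\[
\sup_{t\ge0}\|\psi(t)-e^{i\theta(t)}Q_m(\cdot-x(t))\|_{H^1}\le\veps
\qquad\text{and}\qquad
\lim_{t\to\infty}\frac{x(t)}t\ \text{ exists.}
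\]
\end{corollary}

When $\beta\ge2$, everything outside the clusters is a free wave.

\begin{Theorem}\label{thm:radiation}
Let $\beta\ge2$, and assume $\alpha=0$ or $0<\alpha\le N-1$. There is $m_*=m_*(N,\alpha,p,\Lambda)>0$ with the following property. For every bounded solution, $\mu$ has finitely many atoms $v_1,\dots,v_n$, where $n\ge0$, each of mass at least $m_*$. Moreover, there is $\psi_+\in H^1(\RN)$ such that
\begin{equation}\label{eq:resolution}
\Bigl\|\psi(t)-\sum_{j=1}^n\psi_j(t)-e^{it\Delta}\psi_+\Bigr\|_{H^s}\longrightarrow0
\qquad\text{for every }0\le s<1 .
\end{equation}
In particular, $\mu=\sum_jm_j\delta_{v_j}+2^{-N}|\widehat{\psi}_+(v/2)|^2\dd v$.
\end{Theorem}

For NLS, Theorem~\ref{thm:radiation} covers every dimension and every power from the mass-critical one up to, but excluding, the energy-critical one. Its conclusion is weaker than that of \cite{Tao07} in one respect and stronger in another: the clusters are not shown to be compact, but they have asymptotic velocities. The proof also applies to combined nonlinearities such as the planar cubic--quintic one, for which all solutions are bounded; see Remark~\ref{rem:sums}.

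We do not prove the soliton resolution conjecture. The dynamics inside a cluster is left open. So is the scattering of the nonatomic part when $\beta<2$, where we cannot exclude a singular continuous component of $\mu$.

We now describe the proofs.

\textit{Step 1: Walls.}
The mass-weighted distance beyond a uniformly moving plane is a convex function of time, except for the attraction across the plane. We let the plane move slightly so as to maximize this distance, at a quadratic cost. Maximality has three consequences. The maximum inherits any lower bound on the second time derivative. The optimal plane, or wall, carries little mass. Walls with different velocities stay apart. After averaging over the velocity, the attraction is smaller by a power of $t$.

\textit{Step 2: Approximate convexity.}
It follows that, for convex $h$ of one variable, $t\int h\dd\mu_t$ is convex on $[T,8T]$ up to an error $O(T^{1-c})$. This yields Theorem~\ref{thm:velocity}. Combined with the pseudo-conformal law of Ginibre and Velo \cite{GV}, it also yields Theorem~\ref{thm:energy}.

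\textit{Step 3: Cones of small mass.}
Once $\mu$ is known to exist, its large atoms play the role of the collision planes of the many-body problem. Away from them we prove Strichartz estimates in space-time cones and a propagation estimate. Together these give Theorem~\ref{thm:radiation}.

Convex functions of $x/t$ and the identity in Lemma~\ref{lem:graf} come from \cite{Graf,Der,DG}. Weights depending on the solution have recently been used in a different problem: a slope-constrained projection yields finite-time blow-up for NLS without symmetry or finite variance in \cite{Blow}; see also \cite{Yang}.

Section~\ref{sec:prelim} collects the local conservation laws and two elementary estimates. Section~\ref{sec:velocity} proves Theorem~\ref{thm:velocity} and Corollary~\ref{cor:soliton}. Theorems~\ref{thm:energy} and~\ref{thm:radiation} are proved in Sections~\ref{sec:energy} and~\ref{sec:radiation}, which are independent of each other. Appendix~\ref{app:operators} contains the linear estimates used in Section~\ref{sec:radiation}.

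\section{Preliminaries}\label{sec:prelim}

From now on, $\psi$ is a bounded solution. Unless stated otherwise, $C$ and $c$ denote positive constants; $C$ depends on $N,\alpha,p,\Lambda$, and $c\le1$ depends only on $N,\alpha,p$. Note that $2<q<2N/(N-2)_+$. The Hardy--Littlewood--Sobolev inequality reads
\begin{equation}\label{eq:HLS}
\int_{\RN}(I_\alpha*|u|^p)|w|^p\dd x\le C\|u\|_q^p\|w\|_q^p .
\end{equation}

Put $\rho=|\psi|^2$ and $J=2\operatorname{Im}(\bar\psi\nabla\psi)$. Then $\partial_t\rho+\operatorname{div}J=0$. If $g$ is smooth and all its derivatives of positive order are bounded, then
\begin{equation}\label{eq:virial}
\frac{\mathrm d}{\mathrm dt}\int\nabla g\cdot J
=4\int\nabla^2g(\nabla\psi,\nabla\bar\psi)-\int\rho\,\Delta^2g-\cT_g(\psi).
\end{equation}
Here $\cT_g(u)=\frac{2(p-1)}p\int|u|^{2p}\Delta g$ if $\alpha=0$. If $\alpha>0$, then
\begin{multline*}
\cT_g(u)=\frac2p\iint I_\alpha(x-y)|u(x)|^p|u(y)|^p\\
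\times\Bigl[(p-2)\Delta g(x)+(N-\alpha)\frac{(\nabla g(x)-\nabla g(y))\cdot(x-y)}{|x-y|^2}\Bigr]\dd x\dd y .
\end{multline*}
This is the standard local virial identity. It is justified by mollifying the equation, since $\psi\in L^a_{\rm loc}W^{1,q}$ and $\cN(\psi)\in C_tL^{q'}$. Its right-hand side is continuous in $t$.

\begin{lemma}\label{lem:tension}
Let $\|u\|_{H^1}\le\Lambda$, and suppose that $\nabla^2g=0$ outside a set $S$. For $\ell\ge1$, let $S_\ell$ be the closed $\ell$-neighborhood of $S$. Then
\[
|\cT_g(u)|\le C\|\nabla^2g\|_\infty\bigl(\|u\|_{L^q(S_\ell)}^p+\ell^{-c}\bigr).
\]
\end{lemma}

\begin{proof}
The case $\alpha=0$ is immediate. For $\alpha>0$, the bracket in $\cT_g$ is bounded by $C\|\nabla^2g\|_\infty$. If $|x-y|\le\ell$, it vanishes unless $x\in S_\ell$, and we apply \eqref{eq:HLS}. If $|x-y|>\ell$, then $I_\alpha(x-y)\le C\ell^{-c}I_{\alpha+c}(x-y)$. For small $c$ we have $\alpha+c<N$ and $2<2Np/(N+\alpha+c)<q$, so \eqref{eq:HLS} applies with $\alpha+c$ in place of $\alpha$.
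\end{proof}

\begin{lemma}\label{lem:local-mass}
Let $\|u\|_{H^1}\le\Lambda$. If $\int_P|u|^2\le m$ for every unit lattice cube $P$ meeting a set $S$, then $\|u\|_{L^q(S)}\le Cm^c$.
\end{lemma}

\begin{proof}
On each such cube, the Gagliardo--Nirenberg inequality gives $\|u\|_{L^q(P)}\le Cm^c$. Moreover, $\sum_P\|u\|_{L^q(P)}^2\le C\Lambda^2$. Now use
\[
\|u\|_{L^q(S)}^q\le\sup_P\|u\|_{L^q(P)}^{q-2}\sum_P\|u\|_{L^q(P)}^2 .\qedhere
\]
\end{proof}

We write $\nabla_t=\nabla-\frac{ix}{2t}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$.

\begin{lemma}\label{lem:graf}
Let $h$ be smooth and convex, with $h(y)=\langle y\rangle$ outside a compact set, and put $g_t(x)=t\,h(x/t)$. Then, for $T\ge1$,
\[
\int_1^T\int_{\RN}\nabla^2h(x/t)\bigl(\nabla_t\psi,\overline{\nabla_t\psi}\bigr)\dd x\frac{\dd t}t
\le C_h\Lambda^2+\int_1^T|\cT_{g_t}(\psi)|\dd t .
\]
The same holds for solutions of the free equation, without the last term.
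\end{lemma}

\begin{proof}
With $y=x/t$, let $\Theta(t)=\int[(h-y\cdot\nabla h)\rho+\nabla h\cdot J]\dd x$. Then $|\Theta|\le C_h\Lambda^2$. The continuity equation and \eqref{eq:virial} give
\begin{align*}
\Theta'={}&\frac1t\int\bigl[\nabla^2h(y,y)\rho-2\nabla^2h(y,J)+4\nabla^2h(\nabla\psi,\nabla\bar\psi)\bigr]\\
&-\frac1{t^3}\int\rho\,\Delta^2h-\cT_{g_t}(\psi).
\end{align*}
The bracket equals $4\nabla^2h(\nabla_t\psi,\overline{\nabla_t\psi})$. Integrate in time.
\end{proof}

\section{Approximate convexity and asymptotic velocities}\label{sec:velocity}

Fix a direction in $\RN$. After a rotation, it is the $x_1$-direction. We want to study $\int(x_1-b)_+\rho\dd x$, which may be infinite. We therefore set
\[
\Psi_0(t,b)=\int\bigl[(x_1-b)_+-(x_1)_+\bigr]\rho(t,x)\dd x+n(t),
\qquad
n(t)=\int_0^t\!\!\int_{x_1>0}J_1\dd x\dd s .
\]
If $\psi(0)$ has finite variance, then $\Psi_0(t,b)$ differs from $\int(x_1-b)_+\rho\dd x$ by a constant. For a measurable, compactly supported function $\omega:\R\to[0,1]$, let
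\[
f_\omega(t)=\int_\R\Psi_0(t,vt)\,\omega(v)\dd v .
\]
Then $f_\omega$ is continuous and $|f_\omega(t)|\le C_\omega t$.

\subsection{Walls chosen by the solution}

Fix $T\ge1$, let $t\in[T,8T]$, and put
\[
\ell=T^{1/4},\qquad L=T^{1/2}.
\]
Let $\kappa$ be the convolution of $s_+$ with an even nonnegative mollifier supported in $[-\ell,\ell]$. Then $\kappa$ is convex, $\kappa(s)=s_+$ for $|s|\ge\ell$, and
\begin{equation}\label{eq:kink}
0\le\kappa(s)-s_+\le\ell,\qquad 0\le\kappa''\le C\ell^{-1},\qquad|\kappa''''|\le C\ell^{-3}.
\end{equation}
Define $\Psi$ as $\Psi_0$, but with $\kappa(x_1-b)$ in place of $(x_1-b)_+$. By the continuity equation,
\[
\partial_t\Psi=\int\kappa'(x_1-b)J_1,\qquad
\partial_b\Psi=-\int\kappa'(x_1-b)\rho\in[-M,0].
\]
Thus $\Psi$ is convex in $b$, and it is of class $C^2$ by \eqref{eq:virial}. For $v\in\R$, set
\begin{equation}\label{eq:max}
G(t,v)=\max_{b\in\R}\Bigl[\Psi(t,b)-\frac{(b-vt)^2}{2L}\Bigr],
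\end{equation}
and let $b(t,v)$ be the smallest maximizer. We call the plane $x_1=b(t,v)$ a wall.

\begin{lemma}\label{lem:walls}
The walls have the following properties.
\begin{enumerate}
\item[(1)] $vt-LM\le b(t,v)\le vt$.
\item[(2)] If $v<v'$, then $b(t,v')-b(t,v)\ge(v'-v)t$.
\item[(3)] The mass of $\rho(t)$ in the slab $|x_1-b(t,v)|\le4\ell$ is at most $32\ell/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b(t,v)$ and $b'=b(t,v')$. The first-order condition is
\begin{equation}\label{eq:first-order}
b=vt+L\,\partial_b\Psi(t,b),
\end{equation}
which gives (1).

Test the maximum for $v$ with $b'$, test the maximum for $v'$ with $b$, and add. This gives $(b'-b)(v'-v)\ge0$, so $b'\ge b$. Since $\partial_b\Psi$ is nondecreasing, (2) follows from \eqref{eq:first-order}.

Finally, test the maximum with $b\pm s$, where $s=8\ell$, and add:
\[
\int\bigl[\kappa(z+s)+\kappa(z-s)-2\kappa(z)\bigr]\rho\dd x\le\frac{s^2}L,
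\qquad z=x_1-b .
\]
The bracket is nonnegative. For $|z|\le4\ell$, it is at least $s-|z|-2\ell\ge2\ell$ by \eqref{eq:kink}. This proves (3).
\end{proof}

\subsection{The convexity principle}

\begin{proposition}\label{prop:convex}
For every $T\ge1$, there is a convex function on $[T,8T]$ that differs from $f_\omega$ by at most $C_\omega T^{1-c}$. If $|x|\psi(0)\in L^2$ and $\omega$ is supported in $[0,\infty)$, then $C_\omega$ may be chosen depending on $\psi$ but not on $\omega$.
\end{proposition}

\begin{proof}
Let $G_\omega(t)=\int G(t,v)\omega(v)\dd v$. This is a continuous function on $[T,8T]$.

\textit{Step 1: $G_\omega$ is close to $f_\omega$.}
Choosing $b=vt$ in \eqref{eq:max} gives $G(t,v)\ge\Psi_0(t,vt)$. By Lemma~\ref{lem:walls}(1) and \eqref{eq:kink},
\[
G(t,v)-\Psi_0(t,vt)\le s_0\int_{x_1>vt-s_0}\rho\dd x,
\qquad s_0=\ell+LM\le CT^{1/2}.
\]
Hence
\begin{equation}\label{eq:close}
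0\le G_\omega-f_\omega\le C_\omega T^{1/2}.
\end{equation}
If the variance is finite, then $\|x\psi(t)\|_2\le C_\psi t$ for $t\ge1$. In that case
\[
\int_0^\infty\!\!\int_{x_1>vt-s_0}\rho\dd x\dd v=\frac1t\int(x_1+s_0)_+\rho\dd x\le C_\psi .
\]
So the constant in \eqref{eq:close} is uniform over all $\omega$ supported in $[0,\infty)$.

\textit{Step 2: A function touching $G_\omega$ from below.}
Fix $t_0\in(T,8T)$, and write $b_v=b(t_0,v)$. This is a monotone function of $v$. Move each wall with its own velocity:
\[
\widetilde G(t)=\int\Bigl[\Psi\bigl(t,b_v+v(t-t_0)\bigr)-\frac{(b_v-vt_0)^2}{2L}\Bigr]\omega(v)\dd v .
\]
Then $\widetilde G$ is of class $C^2$, $\widetilde G\le G_\omega$, and $\widetilde G(t_0)=G_\omega(t_0)$. We have
\[
\partial_b^2\Psi=\int\kappa''\rho,\qquad\partial_t\partial_b\Psi=-\int\kappa''J_1,
\]
and $\partial_t^2\Psi$ is given by \eqref{eq:virial}. Moreover,
\[
4|\partial_1\psi|^2-2vJ_1+v^2\rho=|2\partial_1\psi-iv\psi|^2\ge0 .
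\]
Since $\kappa''\ge0$ and $\cT_g$ is linear in $\nabla g$, we obtain
\begin{equation}\label{eq:second}
\widetilde G''(t_0)\ge-\int\rho(t_0)\,\partial_1^4g\dd x-\cT_g(\psi(t_0)),
\qquad
g(x)=\int\kappa(x_1-b_v)\omega(v)\dd v .
\end{equation}

\textit{Step 3: The error terms.}
By Lemma~\ref{lem:walls}(2), for each $x_1$ the set $\{v:|x_1-b_v|\le\ell\}$ has measure at most $2\ell/T$. Hence \eqref{eq:kink} gives
\[
|\nabla^2g|\le\frac CT,\qquad|\partial_1^4g|\le\frac C{T\ell^2}.
\]
The Hessian of $g$ vanishes outside the set $S$ of points within distance $\ell$ of some wall. A unit cube meeting $S_\ell$ lies in a slab $|x_1-b_v|\le4\ell$. By Lemma~\ref{lem:walls}(3) and Lemma~\ref{lem:local-mass},
\[
\|\psi(t_0)\|_{L^q(S_\ell)}\le C(\ell/L)^c .
\]
Lemma~\ref{lem:tension} and \eqref{eq:second} now yield
\[
\widetilde G''(t_0)>-C_1T^{-1-c},
\]
with $C_1$ independent of $t_0$ and $\omega$.

Thus, at each interior point, the continuous function $G_\omega(t)+\frac12C_1T^{-1-c}(t-T)^2$ is touched from below by a $C^2$ function with positive second derivative. Its difference with an affine function therefore has no interior maximum, so it is convex. Together with \eqref{eq:close}, this proves the proposition.
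\end{proof}

\begin{lemma}\label{lem:slopes}
The limit $\sigma_\omega=\lim_{t\to\infty}f_\omega(t)/t$ exists, and
\begin{equation}\label{eq:slope}
\sigma_\omega\ge\frac{f_\omega(2T)-f_\omega(T)}T-C_\omega T^{-c}\qquad(T\ge1).
\end{equation}
The constant is uniform in $\omega$ under the conditions stated in Proposition~\ref{prop:convex}.
\end{lemma}

\begin{proof}
Let $s(T)=(f_\omega(2T)-f_\omega(T))/T$, which is bounded. Proposition~\ref{prop:convex} gives
\begin{equation}\label{eq:almost}
s(T')\ge s(T)-C_\omega T^{-c}
\end{equation}
for $2T\le T'\le4T$. Any $T'\ge2T$ is reached from $T$ by steps of ratio between $2$ and $4$, and the errors form a geometric series. Hence \eqref{eq:almost} holds for all $T'\ge2T$, with a larger constant. It follows that $s(T)$ has a limit $\sigma_\omega$ satisfying \eqref{eq:slope}. Finally,
\[
\frac{f_\omega(t)}t=\sum_{k\ge1,\ 2^k\le t}2^{-k}s(2^{-k}t)+O(t^{-1})\longrightarrow\sigma_\omega .\qedhere
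\]
\end{proof}

\subsection{The limit measure and the clusters}

\begin{proof}[Proof of Theorem~\ref{thm:velocity}]
Test the continuity equation with $1-\zeta(x/r)$. This gives
\[
\int_{|x|>2r}\rho(t)\le\int_{|x|>r}\rho(0)+\frac{Ct}r .
\]
Taking $r$ to be a large multiple of $t$, we see that $(\mu_t)_{t\ge1}$ is tight.

Let $\varphi\in C_c^\infty(\R)$ with $|\varphi''|\le1$, and put $\omega_\pm=(\varphi'')_\pm$. Since $\varphi(s)=\int(s-v)_+\varphi''(v)\dd v$ and $\int\varphi''=0$,
\[
\int\varphi(y_1)\dd\mu_t(y)=\frac{f_{\omega_+}(t)-f_{\omega_-}(t)}t .
\]
This converges by Lemma~\ref{lem:slopes}. The direction was arbitrary, so all weak limit points of $\mu_t$ have the same one-dimensional projections. They therefore have the same Fourier transform, and $\mu_t$ converges to a measure $\mu$ of mass $M$.

Weak convergence is convergence in the L\'evy--Prokhorov metric. Thus there is $d(t)\to0$ such that, for all Borel sets $A$,
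\begin{equation}\label{eq:LP}
\mu_t(A)\le\mu(A_{d(t)})+d(t),\qquad\mu(A)\le\mu_t(A_{d(t)})+d(t),
\end{equation}
where $A_d$ is the $d$-neighborhood of $A$. Put $R(t)=8t\,d(t)+t^{1/2}$. By \eqref{eq:LP}, the masses of $\rho(t)$ in $B(v_jt,R/2)$ and in $B(v_jt,3R)$ both tend to $m_j$. In particular, $\|\psi_j\|_2^2\to m_j$ and
\begin{equation}\label{eq:annulus}
\int_{R/2\le|x-v_jt|\le3R}\rho\dd x\longrightarrow0 .
\end{equation}

Fix $n$, and let $\mu'$ be $\mu$ with its first $n$ atoms removed. As $r\to0$, we have $\sup_y\mu'(B(y,r))\to m_{n+1}$. Let $P$ be a unit cube meeting the complement of $\bigcup_{j\le n}B(v_jt,R)$. For large $t$, the $d(t)$-neighborhood of $P/t$ contains none of $v_1,\dots,v_n$. By \eqref{eq:LP}, $\int_P\rho\le m_{n+1}+o(1)$, uniformly in $P$. Lemma~\ref{lem:local-mass} gives
\begin{equation}\label{eq:outside}
\limsup_{t\to\infty}\|\psi(t)\|_{L^q(\RN\setminus\bigcup_{j\le n}B(v_jt,R))}\le Cm_{n+1}^c ,
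\end{equation}
and \eqref{eq:dispersion} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soliton}]
We may assume $\veps\le\|Q_m\|_2/10$. The compactness of minimizing sequences, the conservation laws and \eqref{eq:orbit} give orbital stability, as in \cite{CL}. This provides $\theta(t)$ and $x(t)$. For some fixed $r_0$ and $M'>M/2$, the ball $B(x(t),r_0)$ carries mass at least $M'$ at all times. By tightness, $x(t)/t$ is bounded for $t\ge1$. Each of its limit points is an atom of $\mu$ of mass at least $M'$, and there is only one such atom.
\end{proof}

\section{The binding energy}\label{sec:energy}

In this section $\beta<2$ and $|x|\psi(0)\in L^2$. Constants may depend on $\psi$, and $t\ge1$. Put
\[
f(t)=\frac1t\int|x|^2\rho\dd x,\qquad u(t)=e^{-i|x|^2/4t}\psi(t),\qquad e(t)=E(u(t)).
\]
Since $\|x\psi(t)\|_2\le Ct$, the function $u(t)$ is bounded in $H^1$. We write $D(t)=D(\psi(t))=D(u(t))$. The virial identity
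\[
(tf)'=2\int x\cdot J,\qquad(tf)''=8\|\nabla\psi\|_2^2-\frac{4\beta}pD
\]
gives
\begin{equation}\label{eq:f-derivatives}
f'=8\bigl(E(\psi)-e\bigr),\qquad
f''=\frac8t\Bigl(\|\nabla u\|_2^2-\frac\beta{2p}D\Bigr).
\end{equation}
Since $\|\nabla u\|_2^2=2e+D/p$, these combine into the pseudo-conformal law
\begin{equation}\label{eq:pseudo}
T^2e(T)=e(1)-\frac{2-\beta}{2p}\int_1^Tt\,D(t)\dd t .
\end{equation}

\subsection{Convergence of the internal energy}

\begin{lemma}\label{lem:internal}
The measure $\mu$ has finite second moment, $e(t)\to\Eb$, and
\begin{equation}\label{eq:e-lower}
\frac1T\int_T^{2T}e(t)\dd t\ge\Eb-CT^{-c}\qquad(T\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\int|v|^2\dd\mu$. By Fatou's lemma, $\sigma\le\liminf f(t)/t<\infty$.

Apply Lemma~\ref{lem:slopes} with $\omega=\mathbf 1_{[0,r]}$. Up to an additive constant, $f_\omega(t)=t\int h_r(y_1)\dd\mu_t$, where
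\[
h_r(s)=\int_0^r(s-v)_+\dd v .
\]
The function $h_r$ grows linearly and the second moments of $\mu_t$ are bounded, so $\sigma_\omega=\int h_r(y_1)\dd\mu$. The constant in \eqref{eq:slope} is independent of $r$, and $h_r\uparrow s_+^2/2$ as $r\to\infty$. Letting $r\to\infty$ and summing over the $2N$ coordinate directions, we obtain
\begin{equation}\label{eq:sigma}
\sigma\ge\frac{f(2T)-f(T)}T-CT^{-c}.
\end{equation}
Summing over dyadic intervals gives $\limsup f(t)/t\le\sigma$. Hence $f(t)/t\to\sigma$.

For fixed $\veps>0$, it follows that the mean of $f'$ on $[t,(1+\veps)t]$ tends to $\sigma$. Since $|f''|\le C/t$, this mean differs from $f'(t)$ by at most $C\veps$. Thus $f'\to\sigma$. The first identity in \eqref{eq:f-derivatives} now gives $e\to\Eb$, and it turns \eqref{eq:sigma} into \eqref{eq:e-lower}.
\end{proof}

\subsection{The energy of the clusters}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
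By \eqref{eq:pseudo} and Lemma~\ref{lem:internal},
\[
\frac2{T^2}\int_1^Tt\,D(t)\dd t\longrightarrow-\frac{4p}{2-\beta}\Eb .
\]
An integration by parts shows that $\frac1T\int_0^TD$ has the same limit. This proves the equality in (1), and hence $\Eb\le0$.

Fix $n$, not larger than the number of atoms. Put
\[
\zeta_j=\zeta\Bigl(\frac{x-v_jt}R\Bigr),\qquad
\zeta_0=\Bigl(1-\sum_{j=1}^n\zeta_j^2\Bigr)^{1/2},\qquad u_j=\zeta_ju .
\]
For large $t$ this is a quadratic partition of unity with gradients $O(1/R)$. Therefore
\[
\|\nabla u\|_2^2=\sum_{j=0}^n\|\nabla u_j\|_2^2+o(1).
\]
By \eqref{eq:annulus} and interpolation, $u$ tends to zero in $L^q$ on the annuli $R/2\le|x-v_jt|\le3R$. After these annuli are removed, the supports of the $u_j$ are at mutual distance at least $R$. As in Lemma~\ref{lem:tension}, their interactions are $O(R^{-c})$. Hence $D(u)=\sum_{j=0}^nD(u_j)+o(1)$. By \eqref{eq:outside} and \eqref{eq:HLS}, $D(u_0)\le Cm_{n+1}^c+o(1)$. We conclude that
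\begin{equation}\label{eq:split}
\Eb\ge\sum_{j=1}^nE(u_j(t))-Cm_{n+1}^c-o(1).
\end{equation}
Since $\|u_j\|_2^2\to m_j$, we have $\liminf E(u_j)\ge\cE(m_j)$. Let $t\to\infty$ and then increase $n$. This completes (1).

If $\Eb<0$, then (1) shows that an atom exists. Also, $D\ge-2pe\to2p|\Eb|$. If $\Eb=0$, we average \eqref{eq:pseudo} over $[T,2T]$ and use \eqref{eq:e-lower}:
\[
-CT^{-c}\le\frac1T\int_T^{2T}e\dd t\le\frac{|e(1)|}{T^2}-\frac{2-\beta}{8pT^2}\int_1^Tt\,D(t)\dd t .
\]
Hence $\int_{T/2}^TD\le CT^{1-c}$, where we may take $c<1$. Dyadic summation proves (2).

Finally, suppose that $\Eb=\sum_j\cE(m_j)$. Then \eqref{eq:split} forces $E(u_j(t))\to\cE(m_j)$ for every $j$. By the compactness of minimizing sequences, the $H^1$-distance from $u_j(t)$ to $\cO_{m_j}$ tends to zero. Now
\[
e^{-iv_j\cdot x/2}\psi_j=e^{-i|v_j|^2t/4}\,e^{i|x-v_jt|^2/4t}\,u_j .
\]
On the support of $\zeta_j$, the gradient of the last phase is $O(R/t)=o(1)$. Since $\cO_{m_j}$ is compact modulo translations, this phase may be replaced by a constant, with an error $o(1)$ in $H^1$. This proves (3).
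\end{proof}

\section{Radiation outside the clusters}\label{sec:radiation}

Throughout this section, the hypotheses of Theorem~\ref{thm:radiation} hold. In particular, $2<a\le2p$.

A pair $(b,r)$ is called admissible if $2/b=N(1/2-1/r)$ and $2\le r<2N/(N-2)_+$. We use the homogeneous and inhomogeneous Strichartz estimates for admissible pairs \cite[Theorem~2.3.3]{Caz}. The pair $(a,q)$ is admissible. We write $\bv=-2i\nabla$ for the velocity operator. For a set $\Omega$ of velocities and a time interval $I$, put
\[
\Phi(\Omega,I)=\int_I\|\psi(t)\|_{L^q(t\Omega)}^a\dd t .
\]
This is finite when $I$ is bounded.

\subsection{Strichartz estimates in cones of small mass}

We consider two kinds of increasing families $(\Omega_r)_{0<r\le2r_0}$.
\begin{itemize}
\item \emph{Cubes:} $\Omega_r=y_0+(-r,r)^N$, with $\Sigma=\overline{\Omega_{2r_0}}$.
\item \emph{Exterior regions:} $\Omega_r=\{|y|>3r_0-r\}$, with $\Sigma=\{r_0\le|y|\le2r_0\}$.
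\end{itemize}
In both cases, set
\[
\gamma(t)=\frac1t\|\nabla_t\psi\|_{L^2(t\Sigma)}^2+t^{-1-c},
\]
with $c>0$ small. Since $\Sigma$ is bounded, $\gamma(t)=O(1/t)$.

\begin{proposition}\label{prop:cone}
There is $m_*=m_*(N,\alpha,p,\Lambda)>0$ such that, if $\mu(\overline{\Omega_{2r_0}})<m_*$, the following hold for some $T_0\ge1$.
\begin{enumerate}
\item[(1)] For both kinds of families, $\sup_{T\ge T_0}\Phi(\Omega_{r_0},[T,2T])<\infty$.
\item[(2)] For cubes, suppose that $\int_1^\infty\gamma\dd t<\infty$. Then $\Phi(\Omega_{r_0},[T_0,\infty))<\infty$. Moreover, for each $\varphi\in C_c^\infty(\Omega_{r_0/2})$, the function $e^{-it\Delta}[\varphi(x/t)\psi(t)]$ converges in $L^2$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\veps\in(0,1)$ be chosen below, and put $m_*=\veps^2$. By Theorem~\ref{thm:velocity}, there is $T_0$ such that
\begin{equation}\label{eq:small}
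\|\psi(t)\|_{L^2(t\Omega_{2r_0})}\le\veps\qquad(t\ge T_0).
\end{equation}
Let $r_0\le r<r'\le2r_0$ and $\delta=(r'-r)/5$. We write $C_\delta$ for constants bounded by a fixed power of $1/\delta$, with a factor that may depend on the family. Constants written $C$ depend only on $N,\alpha,p,\Lambda$.

\textit{Step 1: The localized equation.}
Let $0\le\chi\le1$ be a smooth cutoff supported in $\Omega_{r+4\delta}$, with $\nabla\chi$ supported in $\Sigma$. Assume that its derivatives of order $k$ are $O(\delta^{-k})$. In operator formulas, $\chi$ means multiplication by $\chi(x/t)$. Then
\begin{equation}\label{eq:localized}
(i\partial_t+\Delta)(\chi\psi)=F_\chi-\chi\cN_1-\chi\cN_2,
\qquad
F_\chi=\frac2t\nabla\chi\cdot\nabla_t\psi+\frac{\Delta\chi}{t^2}\psi .
\end{equation}
Here $\cN_1$ is obtained from $\cN(\psi)$ by restricting the convolution to $t\Omega_{r'}$, and $\cN_2=\cN(\psi)-\cN_1$. We claim that, on any interval $I\subset[T_0,\infty)$,
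\begin{align}
\int_It\|F_\chi\|_2^2\dd t&\le C_\delta\int_I\gamma,\label{eq:F}\\
\|\chi\cN_1\|_{L^{a'}(I;L^{q'})}^{a'}&\le C\,\Phi(\Omega_{r'},I),\label{eq:near}\\
\|\chi\cN_2\|_{L^{b'}(I;L^{p'})}^{b'}&\le C_\delta\int_I\gamma.\label{eq:far}
\end{align}
In the last line $(b,p)$ is admissible; this line is needed only for $\alpha>0$, since $\chi\cN_2=0$ when $\alpha=0$.

The first estimate is immediate. For the second, \eqref{eq:HLS} and $a\le2p$ give
\[
\|\chi\cN_1\|_{q'}\le C\|\psi\|_{L^q(t\Omega_{r'})}^{2p-1}\le C\|\psi\|_{L^q(t\Omega_{r'})}^{a-1}.
\]
For the third, the sources of $\cN_2$ are at distance at least $\delta t$ from the support of $\chi(x/t)$. Since $2\le p<q$,
\[
\|\chi\cN_2\|_{p'}\le C(\delta t)^{\alpha-N}\|\psi\|_p^{2p-1}\le C_\delta t^{\alpha-N}.
\]
If $p=2$, then $N-\alpha=\beta\ge2$. If $p>2$, then $b'>1$ and $N-\alpha\ge1$. In both cases $(N-\alpha)b'>1$, which proves \eqref{eq:far}.

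If $I$ is contained in an interval $[\tau,2\tau]$, then \eqref{eq:F} and the Cauchy--Schwarz inequality also give
\begin{equation}\label{eq:F-dyadic}
\|F_\chi\|_{L^1(I;L^2)}^2\le C_\delta\int_I\gamma .
\end{equation}

\textit{Step 2: Small intervals.}
Call a bounded interval $I\subset[T_0,\infty)$ small if
\[
\Phi(\Omega_{r'},I)\le\veps\qquad\text{and}\qquad\int_I\gamma\le c_1\delta^k .
\]
Here $k$ is large and $c_1>0$ is small, depending on $\veps$ and the family. They are chosen so that each term below of the form $C_\delta(\int_I\gamma)^\theta$, with one of finitely many exponents $\theta>0$, is at most $\veps$. We claim that
\begin{equation}\label{eq:one-step}
\Phi(\Omega_r,I)\le C\veps^{a-1}
\end{equation}
for every small interval contained in some $[\tau,2\tau]$, and, in the case of cubes, for every small interval.

In the first situation, choose $\chi=1$ on $\Omega_r$. By the Strichartz estimates and \eqref{eq:small}--\eqref{eq:F-dyadic},
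\[
\|\chi\psi\|_{L^a(I;L^q)}\le C(\veps+\veps^{1/a'}).
\]
This is \eqref{eq:one-step}, since $a/a'=a-1$.

For cubes and general $I$, the term $F_\chi$ is not controlled in $L^1L^2$, and we separate velocities. Choose cutoffs $\chi_0,\eta,\chi$, equal to one on $\Omega_r$, $\Omega_{r+\delta}$, $\Omega_{r+3\delta}$ and supported in $\Omega_{r+\delta}$, $\Omega_{r+2\delta}$, $\Omega_{r+4\delta}$, respectively. Take $\eta$ to be a product of functions of one variable, each of total variation $2$. By the M.~Riesz theorem, $\eta(\bv)$ is then bounded on $L^{q'}$ and, when $\alpha>0$, on $L^{p'}$, uniformly in $\delta$. Put
\[
w=\eta(\bv)\chi\psi,\qquad z=(1-\eta(\bv))\chi_0\psi .
\]
Since $\chi_0\chi=\chi_0$,
\begin{equation}\label{eq:three}
\chi_0\psi=\chi_0w+z+[\eta(\bv),\chi_0]\chi\psi .
\end{equation}
We estimate the three terms in $L^a(I;L^q)$.

The commutator term is at most $C_\delta/t$ in $L^2\cap L^q$, by Lemma~\ref{lem:commutator}. Its norm is therefore at most $\veps$.

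For $w$, apply $\eta(\bv)$ to \eqref{eq:localized}. The support of $\nabla\chi$ is at distance at least $\delta$ from the support of $\eta$. Hence Lemma~\ref{lem:smoothing} and \eqref{eq:F} control the contribution of $F_\chi$. The Strichartz estimates control the other terms, and $\|w\|_{L^a(I;L^q)}\le C\veps^{1/a'}$.

For $z$, note that $\eta=1$ on the support of $\chi_0$. Thus $z=(\eta(x/t)-\eta(\bv))\chi_0\psi$, and Lemma~\ref{lem:commutator} gives
\[
\|z(t)\|_2^2\le C_\delta\,t\gamma(t).
\]
Divide $I$ into consecutive intervals $I'=[\tau,2\tau]$ and one last, shorter interval. Each $I'$ contains a time at which $\|z\|_2^2\le C_\delta\int_{I'}\gamma$. Apply $1-\eta(\bv)$ to \eqref{eq:localized} with the cutoff $\chi_0$, and use the Strichartz estimates starting from that time. With \eqref{eq:near}--\eqref{eq:F-dyadic}, we get
\begin{equation}\label{eq:z}
\|z\|_{L^\infty(I';L^2)\cap L^a(I';L^q)}
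\le C\Phi(\Omega_{r'},I')^{1/a'}+C_\delta\Bigl(\int_{I'}\gamma\Bigr)^{1/2}+C_\delta\Bigl(\int_{I'}\gamma\Bigr)^{1/b'} .
\end{equation}
The last term is absent when $\alpha=0$. On the last interval, \eqref{eq:small} gives the same bound with an additional term $C\veps$. Since $a\ge2\ge\max\{a',b'\}$, we may sum the $a$-th powers. This gives $\|z\|_{L^a(I;L^q)}\le C\veps^{1/a'}$, and \eqref{eq:one-step} follows from \eqref{eq:three}.

\textit{Step 3: Absorption.}
Let $I=[T,2T]$ with $T\ge T_0$ or, for cubes, $I=[T_0,T]$. We can divide $I$ into at most
\[
1+\veps^{-1}\Phi(\Omega_{r'},I)+c_1^{-1}\delta^{-k}\int_I\gamma
\]
small intervals. By \eqref{eq:one-step},
\[
\Phi(\Omega_r,I)\le C\veps^{a-2}\Phi(\Omega_{r'},I)+\frac{C'}{(r'-r)^k}\Bigl(1+\int_I\gamma\Bigr),
\]
where $C'$ is independent of $I$, $r$ and $r'$. Since $a>2$, we can fix $\veps=\veps(N,\alpha,p,\Lambda)$ so that $C\veps^{a-2}\le\frac12$.

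We now use the standard iteration of \cite[Chapter~V, Lemma~3.1]{Gia}. Apply the last inequality along the radii $2r_0-r_0\lambda^j$, $j\ge0$, where $\lambda<1$ and $2\lambda^k>1$. Since $\Phi(\Omega_{2r_0},I)<\infty$, we obtain
\[
\Phi(\Omega_{r_0},I)\le C''\Bigl(1+\int_I\gamma\Bigr),
\]
with $C''$ independent of $I$. This proves (1) and the first assertion of (2).

\textit{Step 4: Convergence.}
Under the hypotheses of (2), repeat the decomposition \eqref{eq:three} with $r=r_0/2$ and $r'=r_0$. The right-hand sides of \eqref{eq:F}--\eqref{eq:far} on $I=[T,\infty)$ tend to zero as $T\to\infty$. By the Strichartz estimates and Lemma~\ref{lem:smoothing}, $e^{-it\Delta}w(t)$ converges in $L^2$ to some $\phi$. By \eqref{eq:z}, $z(t)\to0$ in $L^2$, and so does the commutator term. Hence, for $\varphi\in C_c^\infty(\Omega_{r_0/2})$,
\[
\varphi(x/t)\psi(t)=\varphi(x/t)e^{it\Delta}\phi+o(1)=e^{it\Delta}\varphi(\bv)\phi+o(1)\quad\text{in }L^2 .
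\]
The last step is \eqref{eq:free-velocity}.
\end{proof}

\subsection{The propagation estimate}

Let $\Gamma=\{v_1,\dots,v_n\}$ be the set of atoms of $\mu$ of mass at least $m_*$. Every $y_0\notin\Gamma$ is the center of a cube to which Proposition~\ref{prop:cone} applies. The proposition also applies to an exterior region when $r_0$ is large.

\begin{proposition}\label{prop:propagation}
For every compact set $K\subset\RN\setminus\Gamma$,
\[
\int_1^\infty\|\nabla_t\psi\|_{L^2(tK)}^2\frac{\dd t}t<\infty .
\]
\end{proposition}

\begin{proof}
We first build a convex function that is affine near $\Gamma$. Let $\lambda_j$ be the affine function tangent to $\langle y\rangle$ at $v_j$, and put $d_j(y)=\langle y\rangle-\lambda_j(y)\ge0$. For small $\veps>0$, the sets $U_j=\{d_j\le4\veps\}$ are compact, pairwise disjoint, and disjoint from $K$. Choose a smooth, convex, nondecreasing function $\vartheta$ that is constant on $[0,\veps]$ and equals the identity on $[3\veps,\infty)$. Define
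\[
h=\lambda_j+\vartheta(d_j)\ \text{ on }U_j,\qquad h(y)=\langle y\rangle\ \text{ elsewhere}.
\]
Then $h$ is smooth and convex, $\nabla^2h$ is uniformly positive on $K$, and $\nabla^2h=0$ near $\Gamma$.

Choose $\delta>0$ so that the closed $\delta$-neighborhood $S'$ of the support of $\nabla^2h$ does not meet $\Gamma$. Cover $S'$ by one exterior region and finitely many cubes, each of the form $\Omega_{r_0}$ in Proposition~\ref{prop:cone}. Part (1) of that proposition shows that $\Phi(S',[T,2T])$ is bounded for large $T$.

Apply Lemma~\ref{lem:tension} to $g_t=t\,h(x/t)$, with $\ell=\delta t$. With constants now depending on $h$ and $\psi$, H\"older's inequality gives
\[
\int_T^{2T}|\cT_{g_t}(\psi)|\dd t
\le\frac CT\int_T^{2T}\bigl(\|\psi\|_{L^q(tS')}^p+t^{-c}\bigr)\dd t
\le CT^{-\min\{1,\,p/a\}}+CT^{-c}.
\]
This is summable over dyadic $T$. Lemma~\ref{lem:graf} completes the proof.
\end{proof}

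\subsection{The free wave}

\begin{proof}[Proof of Theorem~\ref{thm:radiation}]
By Proposition~\ref{prop:propagation}, part (2) of Proposition~\ref{prop:cone} applies to a small cube around each point outside $\Gamma$. Using a partition of unity, we conclude that
\[
\phi_\varphi=\lim_{t\to\infty}e^{-it\Delta}[\varphi(x/t)\psi(t)]
\]
exists in $L^2$ for every $\varphi\in C_c^\infty(\RN\setminus\Gamma)$. By Theorem~\ref{thm:velocity}, $\|\phi_\varphi\|_2=\|\varphi\|_{L^2(\mu)}$.

Choose such functions $0\le\varphi_k\le1$ converging pointwise to $\mathbf 1_{\RN\setminus\Gamma}$. Then $\phi_{\varphi_k}$ is a Cauchy sequence in $L^2$. Call its limit $\psi_+$. For fixed $k$ and large $t$, the supports of $\varphi_k(x/t)$ and of the clusters $\psi_1,\dots,\psi_n$ are disjoint. Each cluster carries mass $m_j+o(1)$, so
\[
\lim_{t\to\infty}\Bigl\|\psi-\sum_{j=1}^n\psi_j-\varphi_k(x/t)\psi\Bigr\|_2^2=\int_{\RN\setminus\Gamma}(1-\varphi_k)^2\dd\mu .
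\]
The right-hand side tends to zero as $k\to\infty$. This proves \eqref{eq:resolution} for $s=0$.

Thus $\psi_+$ is the $L^2$-limit of $e^{-it\Delta}(\psi-\sum_j\psi_j)$, which is bounded in $H^1$. Hence $\psi_+\in H^1$, and interpolation gives \eqref{eq:resolution} for all $s<1$. By \eqref{eq:free-velocity}, the restriction of $\mu$ to $\RN\setminus\Gamma$ is $2^{-N}|\widehat\psi_+(v/2)|^2\dd v$. In particular, $\mu$ has no atoms outside $\Gamma$.
\end{proof}

\begin{remark}\label{rem:sums}
The proofs of Theorems~\ref{thm:velocity} and~\ref{thm:radiation} use only upper bounds on $|\cT_g|$ and $|\cN|$. They therefore apply to bounded solutions when $\cN$ is a finite sum, with real coefficients, of terms that each satisfy the respective hypotheses. In Proposition~\ref{prop:cone}, one takes $\Phi$ to be the sum of the corresponding quantities, and $a$ in \eqref{eq:one-step} to be the smallest time exponent. For example, every $H^1$-solution of
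\[
i\partial_t\psi+\Delta\psi+|\psi|^2\psi-|\psi|^4\psi=0\quad\text{in }\R^2
\]
is bounded, and hence satisfies \eqref{eq:resolution}.
\end{remark}

\appendix
\section{Linear estimates used in the proof}\label{app:operators}

The following facts are standard in spirit; compare \cite{DG}. In each of them, the constant depends polynomially on finitely many derivatives of the cutoffs, as long as their supports stay in a fixed bounded set.

\begin{lemma}\label{lem:commutator}
Let $\eta,\chi\in C_c^\infty(\RN)$, $t\ge1$ and $1\le r\le\infty$. Then
\begin{align*}
\|(\eta(\bv)-\eta(x/t))u\|_2&\le C_\eta\bigl(\|\nabla_tu\|_2+t^{-1}\|u\|_2\bigr),\\
\|[\eta(\bv),\chi(x/t)]u\|_r&\le C_{\eta,\chi}\,t^{-1}\|u\|_r .
\end{align*}
\end{lemma}

\begin{proof}
Write $\eta(y)=\int e^{ik\cdot y}\check\eta(k)\dd k$, and note that $e^{ik\cdot\bv}u=u(\cdot+2k)$. Put $\tilde u=e^{-i|x|^2/4t}u$, so that $\|\nabla\tilde u\|_2=\|\nabla_tu\|_2$. Then
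\[
u(x+2k)=e^{i|x|^2/4t}e^{ik\cdot x/t}e^{i|k|^2/t}\,\tilde u(x+2k).
\]
Hence
\[
\|(e^{ik\cdot\bv}-e^{ik\cdot x/t})u\|_2\le2|k|\,\|\nabla_tu\|_2+|k|^2t^{-1}\|u\|_2 .
\]
Integrating against $|\check\eta|$ proves the first estimate. The second follows in the same way from $|\chi((x+2k)/t)-\chi(x/t)|\le2|k|\,\|\nabla\chi\|_\infty/t$.
\end{proof}

For Schwartz functions, $\|\nabla_te^{it\Delta}\phi\|_2=\|x\phi\|_2/(2t)$. By Lemma~\ref{lem:commutator} and density,
\begin{equation}\label{eq:free-velocity}
\|\eta(x/t)e^{it\Delta}\phi-e^{it\Delta}\eta(\bv)\phi\|_2\longrightarrow0
\qquad\text{for every }\phi\in L^2 .
\end{equation}

\begin{lemma}\label{lem:smoothing}
Let $\eta\in C_c^\infty(\RN)$ be real, and let $S$ be a compact set at distance at least $\delta>0$ from its support. Let $I=[t_0,t_1]\subset[1,\infty)$, and suppose that $F(s)$ is supported in $sS$ for each $s\in I$. Then
\[
\Bigl\|\int_{t_0}^te^{i(t-s)\Delta}\eta(\bv)F(s)\dd s\Bigr\|_{L^\infty(I;L^2)\cap L^a(I;L^q)}
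\le C\Bigl(\int_Is\|F(s)\|_2^2\dd s\Bigr)^{1/2}.
\]
The constant is independent of $I$ and depends polynomially on $1/\delta$.
\end{lemma}

\begin{proof}
Let $u(t)=\eta(\bv)e^{it\Delta}\phi$, so that $\|u(t)\|_{H^1}\le C\|\phi\|_2$. Choose $\xi\in C_c^\infty$ equal to one on $S$ and to zero on the support of $\eta$. Choose $\chi\in C_c^\infty$ equal to one on the support of $\xi$. Since $\xi(\bv)u=0$,
\[
\xi(x/t)u=(\xi(x/t)-\xi(\bv))\chi(x/t)u+[\xi(\bv),\chi(x/t)]u .
\]
Lemma~\ref{lem:commutator} gives
\[
\|u\|_{L^2(tS)}\le C\bigl(\|\chi(x/t)\nabla_tu\|_2+t^{-1}\|\phi\|_2\bigr).
\]
By Lemma~\ref{lem:graf} for the free equation, with $h=\langle y\rangle$,
\[
\int_1^\infty\|\eta(\bv)e^{it\Delta}\phi\|_{L^2(tS)}^2\frac{\dd t}t\le C\|\phi\|_2^2 .
\]
By duality,
\[
\Bigl\|\int_Ie^{-is\Delta}\eta(\bv)F(s)\dd s\Bigr\|_2^2\le C\int_Is\|F(s)\|_2^2\dd s .
\]
Applied to subintervals, this gives the $L^\infty L^2$ bound. Combined with the homogeneous Strichartz estimate, it gives the $L^aL^q$ bound for the integral over all of $I$. Since $a>2$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the integral over $s<t$.
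\end{proof}

\end{document}
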